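\documentclass[12pt, leqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{pg}[subsection]{}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Spec}

\begin{document}

\title[Hecke correspondences as linear sections]{Hecke correspondences as
linear sections: integral cycles on Drinfeld modular varieties}
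\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the moduli space of Drinfeld $\F_q[t]$--modules of any rank, we show that
a certain sum of Hecke and Frobenius correspondences is a family of linear
sections of a single projective variety. It follows that values of the
standard $L$--function, with Hecke operators as coefficients, annihilate the
whole integral Chow groups, including their torsion and their Eisenstein part.
\end{abstract}

\maketitle

\section{Introduction}

The work of Laszlo and Olsson \cite{LO} makes $\ell$--adic cohomology and its
six operations available on the moduli stacks of the Langlands correspondence
for function fields. On this cohomology Frobenius satisfies its
characteristic polynomial, which in the cases of interest is an
$L$--function. The conjectures of Beilinson and Bloch \cite{Bei87, Blo84} ask
that the $L$--function govern algebraic cycles as well. This does not follow
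from the theory of sheaves, because the kernel of the cycle class map is not
understood, either rationally or on torsion classes. Our purpose is to prove
such a relation directly for cycles on Drinfeld modular varieties, with
integer coefficients.

We fix $k=\F_q$, $A=k[t]$, $K=k(t)$, an integer $r\geq 1$ and a monic
nonconstant $n\in A$, and we put $\rho=r\deg n$. Let $M$ be the moduli space
of Drinfeld $A$--modules of rank $r$ with full level $n$ structure. It is a
smooth affine $k$--scheme of dimension $r$ lying over $\Sp A[1/n]$, with
generic fiber $M_K$. Let $F:M\to M$ be the $q$--th power Frobenius, and let
$T_i$ be the Hecke correspondence which sums over all separable isogenies of
degree $q^i$ prime to $n$ (see \ref{hecke}). Consider the finite
correspondence
\[
\Theta_d=\sum_{i+e\leq d}F^e\circ T_i\qquad (i,e\geq 0).
\]

\begin{thm}\label{main}
Let $d\geq\rho-1$. There exist an open subset $B$ of an affine space over
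$k$, a morphism $\kappa:M\to B$, and an effective finite correspondence
$\Gamma$ from $B$ to $M$, such that $\Theta_d=\Gamma\circ\kappa$.
\end{thm}

This is an equality of cycles, so it can be applied to any presheaf with
transfers. Let $\T$ be the integral Hecke ring away from $n$, and define
elements of $\T$ by
\[
\vartheta_{d,j}=\sum_{i+e\leq d}q^{je}\,T_i,\qquad
L_{d,j}=\vartheta_{d,j}-\vartheta_{d-1,j}=\sum_{i=0}^{d}q^{j(d-i)}\,T_i .
\]

\begin{thm}\label{chow}
Let $j\geq 1$. The groups $\CH^j(M)$ and $\CH^j(M_K)$ are annihilated by
$\vartheta_{d,j}$ for $d\geq\rho-1$, and by $L_{d,j}$ for $d\geq\rho$.
\end{thm}

Here cycles are taken modulo rational equivalence. No integer is inverted,
not even the characteristic, and there is no error term coming from the
boundary. Similar statements hold for motivic and unramified cohomology
(section \ref{other}).

The element $L_{d,j}$ is a truncated value of the universal standard
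$L$--function. Suppose $r\geq2$, and let $\pi$ be a cuspidal automorphic
representation of $\GL_r$ over $K$, with central character of finite order,
unramified outside the set $\Sigma$ consisting of $\infty$ and the primes
dividing $n$. Its Hecke eigenvalues define a surjection
$\theta_\pi:\T\to\mathcal O_\pi$ onto an order in a number field.

\begin{cor}\label{BB}
Suppose that $j>r/2$, or that $j=r/2$ and $L(\pi,\frac12)\neq0$. Then for $d$
large
\[
c=q^{jd}\,L^\Sigma\bigl(\pi,\,j-\tfrac{r-1}{2}\bigr)
\]
is a nonzero element of $\mathcal O_\pi$, and the localization of
$\CH^j(M_K)$ at $\theta_\pi^{-1}(\q)$ is zero for every prime ideal $\q$ of
$\mathcal O_\pi$ not containing $c$. The largest subgroup and the largest
quotient of $\CH^j(M_K)$ on which $\T$ acts through $\mathcal O_\pi$ are
killed by the norm of $c$.
\end{cor}

For $\q=0$ and $j=r/2$ this is the vanishing predicted by Beilinson and Bloch
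in analytic rank zero. For the remaining $\q$, which are all but finitely
many of the maximal ideals, it also controls torsion cycles and cycles modulo
$\ell$.

Two difficulties arise in the proof of \ref{main}. The first is that the
equation $\psi_tu=u\varphi_t$ of an isogeny is not linear in the pair
$(\psi,u)$. It becomes linear in a suitable projective embedding, which does
not depend on $\varphi$ (section \ref{embedding}). The second is that $M$ is
not proper, so the linear sections might acquire points at infinity. We show
in section \ref{boundary} that they do not. The argument treats the cusps,
the primes of bad reduction and the place $\infty$ together, and needs no
description of the boundary.

There is much earlier work in rank one. There $M$ is a cyclotomic curve and
\ref{chow} is a form of Stickelberger's theorem, proved for all function
fields by Deligne \cite[V]{Tat84} and, by means of Drinfeld modules, by Hayes
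\cite{Hay85}. The closest precedents for \ref{main} are the functions of
Coleman \cite{Col88} and Anderson \cite{And92} on the square of a curve,
whose divisors involve Stickelberger sums of Frobenius graphs. In higher
rank, loci of homomorphisms between shtukas have been related to tautological
bundles by Feng, Yun and Zhang \cite{FYZ}, and Kondo and Yasuda \cite{KY12}
constructed classes in the $K$--theory of Drinfeld modular varieties whose
regulators are $L$--values. The idea of killing Chow groups by comparing a
relation satisfied by Frobenius with its action by $q^j$ is Soul\'e's
\cite{Sou84}; he, and later Kahn \cite{Kah03}, applied it to motives built
from curves.

Our results fall short of the full conjectures. We treat only the field
$\F_q(t)$. We construct no cycles when the $L$--value vanishes. We also do
not prove that $\CH^j(M)$ is finitely generated, or that its support in
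$\Sp\T$ consists of automorphic points.

\section{Drinfeld modules and correspondences}

\begin{pg}
For a $k$--algebra $R$ let $R\{\tau\}$ be the ring of twisted polynomials,
with $\tau a=a^q\tau$. It acts on $R$, with $\tau$ acting as the $q$--th
power. We write $R\{\tau\}_{\leq s}$ for the left $R$--module of polynomials
of degree at most $s$, which is zero for $s<0$. If $R$ is a field then
$R\{\tau\}$ has no zero divisors. An element $\varphi_t\in R\{\tau\}$
determines a $k$--algebra homomorphism $A\to R\{\tau\}$, written
$a\mapsto\varphi_a$.

Let $\Lambda=(A/n)^r$, and fix a $k$--basis $\xi_1,\dots,\xi_\rho$ of
$\Lambda$.
\end{pg}

\begin{defn}
Let $M(R)$ be the set of pairs $x=(\varphi,\lambda)$, where
\begin{enumerate}
\item $\varphi_t=g_0+g_1\tau+\dots+g_r\tau^r\in R\{\tau\}$, and $g_r$ and
$n(g_0)$ are units;
\item $\lambda:\Lambda\to R$ is $k$--linear,
$\lambda(t\xi)=\varphi_t(\lambda(\xi))$ for all $\xi$, and $\lambda(\xi)$ is
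a unit for $\xi\neq0$;
\item $\lambda(\xi_1)=1$.
\end{enumerate}
\end{defn}

This is the usual modular variety \cite[\S5]{Dri74}, the underlying line
bundle being trivialized by the first torsion point. It is an affine, locally
closed subscheme of $\Aff^{r+1}\times\Aff^\rho$. Pairs satisfying only (1)
and (2) form a $\GL_r(A/n)$--torsor over the open subset of $\Aff^{r+1}$
defined by (1), and conjugation by scalars identifies this torsor with
$M\times\mathbb G_m$. Hence $g_0:M\to\Sp A[1/n]$ is smooth of relative
dimension $r-1$.

\begin{pg}\label{hecke}
Let $\Omega$ be an algebraically closed field and let
$x=(\varphi,\lambda)\in M(\Omega)$, with $g_0$ transcendental over $k$.
Regard $\Omega$ as an $A$--module through $\varphi$. Call a finite submodule
$H\subset\Omega$ \emph{admissible} if $H\cap\lambda(\Lambda)=0$, that is, if
its annihilator is prime to $n$. There is then a unique separable
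$u_H\in\Omega\{\tau\}$ with kernel $H$ and $u_H(1)=1$. Since $u_H\varphi_t$
kills $H$, it equals $\varphi^H_tu_H$ for a unique $\varphi^H_t$, which has
degree $r$ and constant term $g_0$. Put
\[
x/H=(\varphi^H,\,u_H\circ\lambda)\in M(\Omega),\qquad
T_i(x)=\sum_{\#H=q^i}[x/H],
\]
where $H$ runs over admissible submodules. For a prime $\p\nmid n$ and
$1\leq s\leq r$, define $T_{\p,s}$ in the same way by summing over
$H\simeq(A/\p)^s$. These are finite \'etale correspondences on $M_K$, and we
use the same symbols for their closures in $M\times_kM$.

We shall see in \ref{identify} that these closures are finite over the first
factor. They therefore lie in the ring $\Cor(M,M)$ of finite correspondences
\cite[Lecture 1]{MVW}. An identity in this ring can be checked at geometric
generic points, where it is a statement about finite submodules of
$\bigoplus_{\p\nmid n}(K_\p/A_\p)^r$. We obtain a homomorphism from the Hecke
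ring
\[
\T=\Z[\,T_{\p,s}:\ \p\nmid n,\ 1\leq s\leq r\,]
\]
to $\Cor(M,M)$. The $T_i$ are the images of the elements of $\T$ given by
Tamagawa's identity \cite[V.2, V.4]{Mac95}
\begin{equation}\label{tamagawa}
\sum_{i\geq0}T_iX^i=\prod_{\p\nmid n}\Bigl(\sum_{s=0}^r(-1)^s
|\p|^{s(s-1)/2}\,T_{\p,s}X^{s\deg\p}\Bigr)^{-1},
\end{equation}
where $|\p|=q^{\deg\p}$ and $T_{\p,0}=1$.
\end{pg}

\section{The projective embedding}\label{embedding}

From here to the end of section \ref{sections} we fix $d\geq\rho-1$.

\begin{lem}\label{interpolation}
Let $(\varphi,\lambda)\in M(R)$ and $s\geq\rho-1$. Every
$u\in R\{\tau\}_{\leq s}$ is uniquely of the form $v\varphi_n+u'$ with
$v\in R\{\tau\}_{\leq s-\rho}$ and $u'\in R\{\tau\}_{\leq\rho-1}$. The map
\[
R\{\tau\}_{\leq s}\longrightarrow R^\rho\oplus R\{\tau\}_{\leq s-\rho},
\qquad u\longmapsto
\bigl(u(\lambda(\xi_1)),\dots,u(\lambda(\xi_\rho)),\,v\bigr)
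\]
is an isomorphism of left $R$--modules. Moreover $u$ kills
$\lambda(\Lambda)$ if and only if $u'=0$.
\end{lem}

\begin{proof}
The polynomial $\varphi_n$ has degree $\rho$ and its leading coefficient is a
unit, so right division by it is possible, unique, and left $R$--linear. It
kills $\lambda(\Lambda)$, so $u$ and $u'$ agree on $\lambda(\Lambda)$. The
matrix of $u'\mapsto(u'(\lambda(\xi_i)))_i$ is the Moore matrix
$(\lambda(\xi_i)^{q^\nu})$. Its determinant is a product of elements
$\lambda(\xi)$ with $\xi\neq0$ \cite[1.3]{Gos96}, and is therefore a unit.
\end{proof}

\begin{pg}\label{defY}
Let $Y=M\times\Aff^{d+1-\rho}$. It is smooth and affine, of pure dimension
\[
D=r+d+1-\rho .
\]
We write its $R$--points as $y=(\psi,\mu,v)$, with $(\psi,\mu)\in M(R)$,
$\psi_t=\sum_\nu h_\nu\tau^\nu$ and
$v=\sum v_\nu\tau^\nu\in R\{\tau\}_{\leq d-\rho}$. Put
\[
\mathbf c=\bigl(\mu(\xi_1),\dots,\mu(\xi_\rho),v_0,\dots,v_{d-\rho}\bigr)
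\in R^{d+1}.
\]
For a vector or a matrix, the exponent $(\nu)$ means that each entry is
raised to the power $q^\nu$. Let $\PP$ be the projective space with
homogeneous coordinates $(\mathbf a,\mathbf b_0,\dots,\mathbf b_r)$, each of
these being a vector of length $d+1$. Define
\begin{equation}\label{iota}
\iota:Y\to\PP,\qquad
y\mapsto\bigl(\mathbf c,\ h_0\mathbf c,\ h_1\mathbf c^{(1)},\ \dots,\
h_r\mathbf c^{(r)}\bigr).
\end{equation}
The first entry of $\mathbf c$ is $1$. In the corresponding affine chart, the
coordinates of $\iota(y)$ include the $h_\nu$ and the entries of $\mathbf c$,
so $\iota$ is an immersion. Let $\overline Y\subset\PP$ be the closure of its
image. We regard $Y$ as a dense open subscheme of $\overline Y$.
\end{pg}

\begin{pg}\label{forms}
Given $x=(\varphi,\lambda)\in M(R)$ and $y\in Y(R)$, let
$u=u(x,y)\in R\{\tau\}_{\leq d}$ be the polynomial corresponding to
$\mathbf c$ under \ref{interpolation}. Thus $u\circ\lambda=\mu$. For
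$\mathbf a\in R^{d+1}$ let $[\mathbf a]$ be the polynomial with coefficient
vector $\mathbf a$. Then
\[
u=[\beta(x)\mathbf c]
\]
for a matrix $\beta\in\GL_{d+1}(\Gamma(M,\mathcal O_M))$. The expression
\[
W_x(\mathbf a,\mathbf b_0,\dots,\mathbf b_r)=
\sum_{\nu=0}^r[\beta(x)^{(\nu)}\mathbf b_\nu]\,\tau^\nu
-[\beta(x)\mathbf a]\,\varphi_t\ \in R\{\tau\}_{\leq d+r}
\]
is $R$--linear in $(\mathbf a,\mathbf b_0,\dots,\mathbf b_r)$. Its quotient
on right division by $\varphi_n$ has degree at most $d+r-\rho=D-1$. The
coefficients of this quotient are $D$ linear forms
\[
l_1(x),\dots,l_D(x)
\]
on $\PP$, whose coefficients are regular functions of $x\in M$.
\end{pg}

\begin{lem}\label{equations}
The value of $W_x$ on the vector \eqref{iota} is $\psi_tu-u\varphi_t$, and it
is right divisible by $\varphi_n$. The closed subscheme $Z\subset M\times Y$
defined by $l_1=\dots=l_D=0$ represents the functor of triples
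$\bigl((\varphi,\lambda),(\psi,\mu),u\bigr)$ with
\[
u\in R\{\tau\}_{\leq d},\qquad \psi_tu=u\varphi_t,\qquad u\circ\lambda=\mu .
\]
\end{lem}

\begin{proof}
We have
$h_\nu\tau^\nu u=[h_\nu\beta(x)^{(\nu)}\mathbf c^{(\nu)}]\,\tau^\nu$, which
gives the value of $W_x$. For $\xi\in\Lambda$,
\[
(\psi_tu-u\varphi_t)(\lambda(\xi))=\psi_t(\mu(\xi))-u(\lambda(t\xi))
=\mu(t\xi)-\mu(t\xi)=0 .
\]
By \ref{interpolation} the remainder of $\psi_tu-u\varphi_t$ modulo
$\varphi_n$ is zero, so this polynomial vanishes exactly when its quotient
does. Finally, again by \ref{interpolation}, giving $v$ is the same as giving
$u$ with $u\circ\lambda=\mu$.
\end{proof}

\section{The boundary}\label{boundary}

The number of equations defining $Z$ equals the dimension of $Y$. The next
proposition shows that these equations have no solutions at infinity.

\begin{prop}\label{key}
Let $\Omega$ be an algebraically closed field and $x\in M(\Omega)$. Every
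common zero of $l_1(x),\dots,l_D(x)$ in $\overline Y(\Omega)$ lies in
$Y(\Omega)$.
\end{prop}

\begin{proof}
Let $z$ be a common zero. By normalizing a curve in $\overline Y_\Omega$
which passes through $z$ and meets $Y_\Omega$, we find a discrete valuation
ring $O\supset\Omega$, with residue field $\Omega$ and fraction field $E$,
and a point $y=(\psi,\mu,v)\in Y(E)$ specializing to $z$. We must show that
$y\in Y(O)$. Call a vector over $E$ \emph{primitive} if its entries lie in
$O$ and its reduction is nonzero. Reduction is denoted by a bar.

Choose $\gamma\in E^\times$ such that $\mathbf c'=\gamma^{-1}\mathbf c$ is
primitive, and put
\[
u'=\gamma^{-1}u(x,y),\qquad
\psi'_t=\gamma^{-1}\psi_t\gamma=\sum_\nu h'_\nu\tau^\nu,\qquad
h'_\nu=\gamma^{q^\nu-1}h_\nu .
\]
Since $\beta(x)\in\GL_{d+1}(\Omega)$, the polynomial
$u'=[\beta(x)\mathbf c']$ is primitive. Next choose $\delta\in O$ such that
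$(\delta,\delta h'_0,\dots,\delta h'_r)$ is primitive. Multiplying the vector
\eqref{iota} by $\delta/\gamma$ gives
\begin{equation}\label{primitive}
\bigl(\delta\mathbf c',\ \delta h'_0\mathbf c',\
\delta h'_1\mathbf c'^{(1)},\ \dots,\ \delta h'_r\mathbf c'^{(r)}\bigr).
\end{equation}
This vector is primitive, so its reduction represents $z$. By
\ref{equations}, the value of $W_x$ on it is
$\delta(\psi'_tu'-u'\varphi_t)$, and this equals $w\varphi_n$, where the
coefficients of $w$ are the values of the $l_i(x)$ on \eqref{primitive}. By
the assumption on $z$ we have $\overline w=0$. Hence
\begin{equation}\label{reduced}
\overline{\delta\psi'_t}\cdot\overline{u'}
=\overline\delta\cdot\overline{u'}\,\varphi_t
\qquad\text{in }\Omega\{\tau\}.
\end{equation}

If $\overline\delta=0$ then $\overline{\delta\psi'_t}\neq0$ by the choice of
$\delta$, and \eqref{reduced} contradicts the absence of zero divisors in
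$\Omega\{\tau\}$. So $\delta$ is a unit, $\psi'_t\in O\{\tau\}$, and
\[
\overline{\psi'_t}\,\overline{u'}=\overline{u'}\,\varphi_t .
\]
Comparing degrees shows that $h'_r$ is a unit. If $\tau^e$ is the lowest
power of $\tau$ occurring in $\overline{u'}$, comparing the coefficients of
$\tau^e$ gives $\overline{h'_0}=g_0^{q^e}$. Thus $n(h'_0)$ is a unit as well.

It follows that $\psi'_n$ is an additive polynomial over $O$ whose leading
and linear coefficients are units, so its nonzero roots in $E$ are units. The
elements $\gamma^{-1}\mu(\xi)$ with $\xi\neq0$ are such roots. Taking
$\xi=\xi_1$ shows that $\gamma$ is a unit. Therefore $\mathbf c$ and the
$h_\nu$ are integral, and $h_r$, $n(h_0)$ and the $\mu(\xi)$ for $\xi\neq0$
are units. This means that $y\in Y(O)$.
\end{proof}

\section{Linear sections}\label{sections}

\begin{pg}\label{defB}
Let $V$ be the affine space of $D$--tuples of linear forms on $\PP$, and let
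$\overline I\subset V\times\overline Y$ be the scheme of their common zeros.
It is a vector subbundle of corank $D$ of the trivial bundle
$V\times\overline Y\to\overline Y$. Let $B\subset V$ be the set of tuples
having no common zero on $\overline Y-Y$. It is open because
$\overline Y-Y$ is proper. Let $I\subset B\times Y$ be the restriction of
$\overline I$ to $B$.

By \ref{key}, the rule $x\mapsto(l_1(x),\dots,l_D(x))$ defines a morphism
\[
\kappa:M\to B,
\]
and by construction $Z=M\times_BI$.
\end{pg}

\begin{lem}\label{flat}
The morphisms $I\to B$ and $Z\to M$ are finite and flat.
\end{lem}

\begin{proof}
The scheme $I$ is closed both in $B\times\overline Y$ and in $B\times Y$. So
it is proper and affine over $B$, hence finite. It is open in a vector bundle
of rank $\dim V-D$ over $Y$, so it is smooth of pure dimension $\dim B$. A
finite morphism between smooth schemes of the same pure dimension is flat.
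The assertion for $Z$ follows by base change.
\end{proof}

\begin{prop}\label{identify}
Let $x=(\varphi,\lambda)\in M(\Omega)$ be a geometric point with $g_0$
transcendental over $k$. The fiber $Z_x$ is reduced, and its points are the
triples
\[
\bigl(x,\ F^e(x/H),\ \tau^eu_H\bigr),
\]
where $H$ is admissible, $e\geq 0$, and $\dim_kH+e\leq d$. In particular the
correspondences of \ref{hecke} are finite over the first factor.
\end{prop}

\begin{proof}
Let $(x,(\psi,\mu),u)$ be a point of $Z_x$, described as in \ref{equations}.
Then $u(1)=1$, so $u\neq0$, and we can write $u=\tau^eu_0$ with $u_0$
separable. The kernel $H$ of $u$ on $\Omega$ is stable under $\varphi_t$
because $\psi_tu=u\varphi_t$. It meets $\lambda(\Lambda)$ trivially because
$\mu$ is injective. So $H$ is admissible and $u_0=u_H$. As $u$ determines
$(\psi,\mu)$, we get $(\psi,\mu)=F^e(x/H)$. Conversely each of these triples
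lies in $Z_x$, since $\deg(\tau^eu_H)=e+\dim_kH$.

We now show that the tangent space of $Z_x$ at this point is zero. A tangent
vector is determined by polynomials $u+\epsilon u_1$ and
$\psi_t+\epsilon\psi_1$ over $\Omega[\epsilon]/(\epsilon^2)$, with
$\deg\psi_1\leq r$ and $u_1(1)=0$. Since $\tau\epsilon=0$, the isogeny
equation becomes
\begin{equation}\label{tangent}
u_1\varphi_t=h_0u_1+\psi_1u,\qquad h_0=g_0^{q^e}.
\end{equation}
Right multiplication by $\varphi_t$ induces an $\Omega$--linear endomorphism
of
\[
Q=\Omega\{\tau\}/\Omega\{\tau\}u,
\]
and by \eqref{tangent} it multiplies the class of $u_1$ by $h_0$.

The subspace of $Q$ with basis $\tau^\nu u_H$ $(0\leq\nu<e)$ is stable. The
formula $u_H\varphi_t=\varphi^H_tu_H$ shows that the endomorphism is
triangular on it, with diagonal entries $g_0^{q^\nu}$. The quotient of $Q$ by
this subspace is $\Hom_k(H,\Omega)$, on which the eigenvalues are algebraic
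over $k$. As $g_0$ is transcendental, $h_0$ is not an eigenvalue on $Q$.

Hence $u_1=wu$ for some $w\in\Omega\{\tau\}$, and \eqref{tangent} gives
$\psi_1=w\psi_t-h_0w$. Since $\deg\psi_1\leq r$, the polynomial $w$ is a
scalar. Then $w=u_1(1)=0$, so $u_1=0$ and $\psi_1=0$.

Finally, for $i\leq d$ the support of $T_i$ is contained in the image of $Z$
in $M\times M$, which is finite over $M$ by \ref{flat}. Since $d$ can be
taken arbitrarily large, and each $T_{\p,s}$ is part of some $T_i$, the last
assertion follows.
\end{proof}

\begin{proof}[Proof of \ref{main}]
By \ref{flat}, the cycle $[I]$ is a finite correspondence from $B$ to $Y$.
The cycle of a finite flat subscheme is compatible with base change
\cite[\S3]{SV00}, so $[I]\circ\kappa=[Z]$ in $\Cor(M,Y)$. Let
$\mathrm{pr}:Y\to M$ be the projection and put
$\Gamma=\mathrm{pr}\circ[I]$. By \ref{identify}, the correspondences
$\Gamma\circ\kappa=\mathrm{pr}\circ[Z]$ and $\Theta_d$ agree at every
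geometric generic point of $M$. They are therefore equal.
\end{proof}

\begin{rem}
The proof shows that the zero-cycle $\Theta_d(x)$ is the projection to $M$ of
the intersection of $\overline Y$ with a linear subspace of codimension $D$.
Only the linear subspace depends on $x$. In particular
$\deg\overline Y=\sum_{i\leq d}(d+1-i)\deg T_i$.
\end{rem}

\section{Chow groups}

\begin{prop}\label{anyfield}
Let $k'$ be any field extension of $k$. For $d\geq\rho-1$ and $j\geq1$, the
endomorphism $\Theta_d^*$ of $\CH^j(M\times_kk')$ is zero.
\end{prop}

\begin{proof}
The functor $\CH^j$ is a presheaf with transfers on smooth $k'$--schemes
\cite[2.5]{MVW}. By \ref{main}, $\Theta_d^*=\kappa^*\Gamma^*$ factors through
$\CH^j(B\times_kk')$. This group is a quotient of the $j$--th Chow group of
an affine space, which is zero.
\end{proof}

\begin{proof}[Proof of \ref{chow}]
The morphism $F$ is flat and is the identity on the underlying space. In a
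regular local ring of dimension $j$, the ideal generated by the $q$--th
powers of the elements of the maximal ideal has colength $q^j$. So $F^*$ is
multiplication by $q^j$ on $\CH^j(M)$, and $\Theta_d^*$ acts on this group as
$\vartheta_{d,j}$. By \ref{anyfield} this operator is zero for
$d\geq\rho-1$, and hence so is $L_{d,j}$ for $d\geq\rho$. The Hecke
correspondences lie over $\Sp A[1/n]$, so the surjection
$\CH^j(M)\to\CH^j(M_K)$ is $\T$--linear.
\end{proof}

\begin{rem}
The theorem applies equally to classes which are not cuspidal. For example,
let $j\geq1$ and let $z\in\CH^j(M)$ satisfy $T_iz=(\deg T_i)z$ for $i<\rho$.
Then $z$ is killed by the positive integer
$\sum_{i+e<\rho}q^{je}\deg T_i$.
\end{rem}

\section{$L$--functions}

\begin{pg}\label{automorphic}
Let $r\geq2$ and let $\pi$ be as in the introduction. The homomorphism
$\theta_\pi:\T\to\C$ sends $T_{\p,s}$ to $|\p|^{s(r-s)/2}$ times the $s$--th
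elementary symmetric function of the Satake parameters of $\pi_\p$. We use
the following known results.
\begin{enumerate}
\item The integer-valued cusp forms of a given level which are invariant
under a given central id\`ele of nonzero degree form a lattice of finite rank
\cite{Har74}. It is stable under $\T$, so the image $\mathcal O_\pi$ of
$\theta_\pi$ is an order in a number field.
\item The complete $L$--function $L(\pi,s)$ and the inverses of its local
factors are polynomials in $q^{-s}$ \cite{GJ72}.
\item Every local component of $\pi$ is tempered, and all zeros of $L(\pi,s)$
have real part $\frac12$ \cite[VI.10]{Laf02}. In particular the local factors
have no poles in the half-plane $\mathrm{Re}(s)>0$.
\end{enumerate}
\end{pg}

\begin{proof}[Proof of \ref{BB}]
By \eqref{tamagawa},
\[
\sum_{i\geq0}\theta_\pi(T_i)\,q^{-is}
=L^\Sigma\bigl(\pi,s-\tfrac{r-1}{2}\bigr),
\]
and by \ref{automorphic} (2) this is a polynomial in $q^{-s}$. Take
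$d\geq\rho$ at least equal to its degree. Then $\theta_\pi(L_{d,j})=c$.

The number $s_0=j-\frac{r-1}2$ is at least $\frac12$, with equality exactly
when $j=r/2$. By \ref{automorphic} (3) and the hypothesis,
$L(\pi,s_0)\neq0$, and the factors at the places of $\Sigma$ are finite and
nonzero at $s_0$. Hence $c\neq0$.

By \ref{chow}, $L_{d,j}$ annihilates $\CH^j(M_K)$. If $c\notin\q$ then
$L_{d,j}$ is a unit in the localization of $\T$ at $\theta_\pi^{-1}(\q)$, so
the localized module is zero. A subgroup or quotient on which $\T$ acts
through $\mathcal O_\pi$ is killed by $c$, and $c$ divides its norm in
$\mathcal O_\pi$.
\end{proof}

\section{Motivic and unramified cohomology}\label{other}

For other theories the cohomology of $B$ need not vanish. We therefore
restrict to classes which are regular at infinity. In this section
$d\geq\rho-1$ and $j\geq1$.

\begin{prop}\label{motivic}
Let $f:M\to X$ be a morphism to a smooth projective $k$--scheme, and let
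$z\in H^m(X,\Z(j))$. Then $\vartheta_{d,j}(f^*z)$ lies in the image of
$H^m(\Sp k,\Z(j))$. In particular it is zero if $m\neq1$, and is killed by
$q^j-1$ if $m=1$.
\end{prop}

\begin{proof}
Identify motivic cohomology with higher Chow groups, compatibly with
transfers \cite[Lectures 17--19]{MVW}. Let $I'$ be the closure in
$\overline I\times X$ of the graph of the composite $I\to Y\to M\to X$. The
projection $I'\to V$ is projective, and its restriction over $B$ is $I\to B$.

Since $X$ is smooth, the graph of $I'\to X$ is a regular embedding. So $z$
has a pullback in $\CH^j(I',2j-m)$, whose restriction to $I$ is the usual
one. Its pushforward is a class in
\[
H^m(V,\Z(j))=H^m(\Sp k,\Z(j))
\]
which restricts to $\Gamma^*f^*z$ on $B$. Thus
$\Theta_d^*f^*z=\kappa^*\Gamma^*f^*z$ comes from $\Sp k$.

Frobenius acts by $q^j$ on motivic cohomology of weight $j$ \cite[\S4]{GL00},
so $\Theta_d^*=\vartheta_{d,j}$ on this group. Finally $H^m(\Sp k,\Z(j))$ is
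zero for $m\neq1$ and is cyclic of order $q^j-1$ for $m=1$.
\end{proof}

Let $N$ be an integer prime to $q$. Write
$H^m_{\mathrm{nr}}(M,\mu_N^{\otimes j})$ for the group of Galois cohomology
classes at the generic points of $M$ which are unramified at every discrete
valuation of rank one \cite[\S4]{CT95}.

\begin{prop}\label{unramified}
For $m\geq2$, the group $H^m_{\mathrm{nr}}(M,\mu_N^{\otimes j})$ is
annihilated by $\vartheta_{d,j}$.
\end{prop}

\begin{proof}
An unramified class $\alpha$ is a section over $M$ of the Zariski sheaf
$\mathcal H^m(\mu_N^{\otimes j})$. This sheaf has transfers
\cite[Lecture 22]{MVW}, and its sections over a smooth scheme are determined
by their values at the generic points. At the generic point of $B$, the class
$\Gamma^*\alpha$ is obtained by restricting $\alpha$ to the generic points of
$I$ and taking the corestriction. Both operations preserve unramified
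classes. Since $B$ is rational, $\Gamma^*\alpha$ comes from
$H^m(k,\mu_N^{\otimes j})$ \cite[\S4.1]{CT95}, and this group is zero for
$m\geq2$. Hence $\Theta_d^*\alpha=0$.

The absolute Frobenius acts trivially on the \'etale site and by the $q$--th
power on $\mu_N$. So $F^*=q^j$ on these classes, and
$\Theta_d^*=\vartheta_{d,j}$.
\end{proof}

\begin{cor}
With the notation and hypotheses of \ref{BB}, let $\q$ be a prime ideal of
$\mathcal O_\pi$ not containing $c$. Then for all $m\geq2$ and all $N$ prime
to $q$, the localization of $H^m_{\mathrm{nr}}(M,\mu_N^{\otimes j})$ at
$\theta_\pi^{-1}(\q)$ is zero.
\end{cor}

\begin{proof}
By \ref{unramified} this $\T$--module is annihilated by $L_{d,j}$, which does
not lie in $\theta_\pi^{-1}(\q)$.
\end{proof}

\end{document}
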